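\documentcl​ass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dens}{dens}

\title{The Transcendence Problem for Almost All Gamma Values at Rational Points}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{The Transcendence Problem for Almost All Gamma Values}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
The gamma values with denominator \(q\) are the numbers \(\Gamma(1/q),\ldots,\Gamma((q-1)/q)\). All of them are expected to be transcendental, yet even the irrationality of \(\Gamma(1/5)\) is open.

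In this paper, we prove that almost all gamma values are transcendental. At most \(O(\sqrt q)\) of those with denominator \(q\) are algebraic, and the \(q-1\) values span a space of dimension at least a constant times \(q^{2/3}\) over the algebraic numbers. Our main theorem goes well below the square root: at most \(\exp(O(\sqrt{\log q\log\log q}))\) of the values are rational, and at most \(q^{o(1)}\) are algebraic of degree \(q^{o(1)}\). The results are unconditional and place no restriction on the heights of the values.
\end{abstract}

\section{Introduction}

\subsection*{Background}

The \emph{Transcendence Problem} for the gamma function asks whether \(\Gamma(a)\) is transcendental for every \(a\in\Q\setminus\Z\). A positive answer is the most basic prediction of the conjectures of Rohrlich and Lang (see the survey \cite{W06}). The answer is known when \(a\) has denominator \(2\), \(3\), \(4\) or \(6\). To our knowledge, no other individual value has been proved irrational.

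We study the density form of the problem: \emph{is \(\Gamma(a)\) transcendental for almost all rational \(a\)?} Since \(\Gamma(z+1)=z\Gamma(z)\), we may take \(0<a<1\). For integers \(q\ge3\) and \(d\ge1\), put \(I_q:=\{1/q,\ldots,(q-1)/q\}\) and
\begin{align*}
\cA(q)&:=\{a\in I_q:\Gamma(a)\text{ is algebraic}\},\\
\cA_d(q)&:=\{a\in I_q:\Gamma(a)\text{ is algebraic of degree at most }d\}.
\end{align*}
The reflection formula and the transcendence of \(\pi\) show that \(a\) and \(1-a\) cannot both lie in \(\cA(q)\). Thus \(|\cA(q)|\le (q-1)/2\). We are not aware of an earlier bound of the form \(o(q)\), even for the set \(\cA_1(q)\) on which \(\Gamma\) is rational.

\subsection*{Contributions}

We answer the density question affirmatively.
\begin{alphaenumerate}
\item We have \(|\cA(q)|=O(\sqrt q)\). Hence \(\Gamma(a)\) is transcendental for a set of rationals \(a\in(0,1)\) of density one, when the rationals are ordered by denominator (Theorem~\ref{thm:sqrt}).
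\item The \(\Qbar\)-span of \(\{\Gamma(a):a\in I_q\}\) has dimension at least \(cq^{2/3}\) for an absolute constant \(c>0\) (Theorem~\ref{thm:dim}).
\item For every integer \(h\ge2\) we have \(|\cA_d(q)|\le q^{1/h}(3000h^3d^h\log q)^{2h}\) (Theorem~\ref{thm:main}). In particular,
\[
|\cA_1(q)|\le\exp\bigl(O(\sqrt{\log q\log\log q})\bigr),
\]
and \(|\cA_d(q)|\le q^{o(1)}\) whenever \(d\le q^{o(1)}\) (Corollaries~\ref{cor:rational} and~\ref{cor:degree}).
\end{alphaenumerate}
The first two results are short deductions from a theorem of Wolfart and W\"ustholz. The third is our main result, and it needs a new transcendence argument. None of them decides the nature of a particular new value, so the Transcendence Problem for individual values remains open.

\subsection*{Approach}

Our starting point is Kenison's work on the Threshold Problem for hypergeometric sequences \cite{K24}. There, the limit of a sequence is written as a quotient of gamma products whose arguments have equal sums. The reflection formula rewrites the quotient in terms of \(\pi\) and exponentials, and a transcendence theorem then excludes an unwanted equality. That paper names the arithmetic of rational gamma values as an obstacle and does not study it.

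We apply the same idea in the opposite direction. If too many gamma values were algebraic, we could build from them hypergeometric sequences with impossible limits.

\begin{example}\label{ex:intro}
Suppose that \(a,b\in\cA(q)\). The hypergeometric sequence \(v_n=\Gamma(a+n)\Gamma(b-n)\) has algebraic terms. By reflection,
\[
|v_n|\sim\frac{\pi}{\sin(\pi b)}\,n^{a+b-1}.
\]
The constant here is transcendental, so no power \(v_n^k\) with \(k\ge1\) is a rational function of \(n\).
\end{example}

In \cite{K24} the equal sums come from the recurrence. Here they come from the pigeonhole principle: a large subset of \(I_q\) contains many \(h\)-tuples with the same sum. For \(h=2\) the resulting products are beta values up to a common factor, and their linear relations are known.

For \(h>2\) we have no such theorem. Instead we use the fact that \(1/(\Gamma(s_1)\cdots\Gamma(s_h))\) has only exponential growth on a hyperplane \(s_1+\cdots+s_h=c\). An auxiliary function produces a polynomial relation among its algebraic values. The argument of Example~\ref{ex:intro} lets us eliminate the gamma product from that relation. What remains is a hypersurface of small degree through a large part of a periodic set, and this forces the set to be sparse.

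\subsection*{Related Work}

\subparagraph*{Individual Gamma Values.}
Lindemann's theorem settles \(\Gamma(1/2)\), and Chudnovsky's work settles the denominators \(3\), \(4\) and \(6\) \cite{C84}. Grinspan showed that at least two of \(\pi\), \(\Gamma(1/5)\) and \(\Gamma(2/5)\) are algebraically independent \cite{G02}. These results say much more than ours about the denominators that they cover.

\subparagraph*{Beta Values.}
Schneider proved that \(\Gamma(a)\Gamma(b)/\Gamma(a+b)\) is transcendental when \(a,b,a+b\in\Q\setminus\Z\) \cite{S41}. So \(\cA(q)\) is sum-free modulo \(1\), which for prime \(q\) gives \(|\cA(q)|\le(q+1)/3\) by the Cauchy--Davenport theorem. Wolfart and W\"ustholz determined the linear relations among beta values \cite{WW85}. The coincidences behind those relations were classified by Koblitz and Rohrlich \cite{KR78} and by Aoki \cite{A91}. We need only a weak consequence of the classification, and prove it directly.

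\subparagraph*{Counting Algebraic Values.}
Besson \cite{B14} and Boxall and Jones \cite{BJ15} bound the number of algebraic points on pieces of the graph of \(\Gamma\) when both coordinates have bounded degree and height. Such bounds do not imply irrationality, because they leave open the possibility of rational values of enormous height. Results without a height restriction are known for other families, including odd zeta values \cite{BR01}, digamma values \cite{MS07}, and derivatives of \(\Gamma\) \cite{P26}.

\subparagraph*{Transcendence Methods.}
The proof of Theorem~\ref{thm:main} borrows several devices. The auxiliary function is built as in Waldschmidt's version of Schneider's method \cite{W81}, with the binomial polynomials of Fel'dman (see \cite{W00}). The descending chain of varieties comes from the zero estimates of Masser \cite{M81} and Philippon \cite{P86}.

\subsection*{Structure and Outline}

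Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:two} treats products of two gamma values and proves Theorems~\ref{thm:sqrt} and~\ref{thm:dim}. Section~\ref{sec:many} treats longer products and proves Theorem~\ref{thm:main}; it does not depend on Section~\ref{sec:two}. Section~\ref{sec:conclusion} discusses the limits of the method. Three routine proofs are deferred to Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

We write \(\{x\}\) for the fractional part of \(x\), \(\|s\|\) for the maximum norm of a vector, and \(\hgt(\alpha)\) for the absolute logarithmic Weil height of an algebraic number.

\subparagraph*{The Gamma Function.}
We use Stirling's formula and the reflection formula \(\Gamma(z)\Gamma(1-z)=\pi/\sin(\pi z)\). For an integer \(h\ge2\), define the entire function
\[
G(s):=\frac1{\Gamma(s_1)\cdots\Gamma(s_h)}\qquad(s\in\CC^h).
\]
The next two lemmas show that, when \(s_1+\cdots+s_h\) is fixed, the factorials cancel from both the size and the height of \(G\). They are proved in Appendix~\ref{app}.

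\begin{lemma}\label{lem:growth}
If \(R\ge1\) and \(|z|\le R\), then \(|1/\Gamma(z)|\le R^{-\operatorname{Re}z}\,\eu^{6R}\).
\end{lemma}

\begin{lemma}\label{lem:height}
Let \(R\ge2\) be an integer. Suppose that \(a\in I_q^h\), that \(x\in a+\Z^h\), that \(\|x\|\le R\), and that \(x_1+\cdots+x_h=c\). Then \(G(x)/G(a)\) is a non-zero rational number, and
\[
\hgt\bigl(G(x)/G(a)\bigr)\le hR\,(2\log q+\log h)+O(\log R).
\]
The implied constant depends only on \(h\) and \(c\).
\end{lemma}

\subparagraph*{Hypergeometric Sequences.}
We identify two complex sequences if they agree for all large \(n\). A sequence \(v\) with non-zero terms is \emph{hypergeometric} if \(v(n+1)/v(n)\) is a rational function of \(n\). Two such sequences are \emph{similar} if their quotient is a rational function of \(n\). The following fact is standard (cf.\ \cite{PWZ}), and a proof is included in Appendix~\ref{app}.

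\begin{lemma}\label{lem:casorati}
Let \(v_1,\ldots,v_m\) be pairwise dissimilar hypergeometric sequences. Then the determinant of the matrix \((v_k(n+t))_{0\le t<m,\,1\le k\le m}\) is non-zero for infinitely many \(n\).
\end{lemma}

The next lemma generalises Example~\ref{ex:intro}.

\begin{lemma}\label{lem:reflection}
Let \(x\in(\Q\setminus\Z)^h\), and suppose that each \(\Gamma(x_i)\) is algebraic. Let \(u\in\Z^h\) be non-zero with \(u_1+\cdots+u_h=0\). Then the sequences \(n\mapsto G(x+nu)^k\), for \(k=0,1,2,\ldots\), are hypergeometric and pairwise dissimilar.
\end{lemma}

\begin{proof}
The identity \(\Gamma(z+1)=z\Gamma(z)\) shows that the sequences are hypergeometric and have algebraic terms. If \(u_i\ne0\), then as \(n\to\infty\),
\[
|\Gamma(x_i+nu_i)|\sim\gamma_i\sqrt{2\pi}\,(n|u_i|)^{x_i+nu_i-1/2}\,\eu^{-nu_i}.
\]
For \(u_i>0\) this is Stirling's formula, with \(\gamma_i=1\). For \(u_i<0\) we first apply reflection, and obtain \(\gamma_i=1/|2\sin(\pi x_i)|\). In both cases \(\gamma_i\) is algebraic. Let \(\nu>0\) be the number of non-zero entries of \(u\). Since the \(u_i\) sum to zero, multiplying the estimates gives
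\begin{equation}\label{eq:asymptotic}
|G(x+nu)|\sim\gamma\,\pi^{-\nu/2}\mu^n n^{\kappa},
\end{equation}
where \(\gamma>0\) is algebraic, \(\mu>0\), and \(\kappa\in\Q\).

If two of the sequences were similar, then \(G(x+nu)^k\) would be a rational function of \(n\) for some \(k\ge1\). A rational function with algebraic values at all large integers is defined over \(\Qbar\). So \(|G(x+nu)|^k\sim\alpha n^j\) with \(\alpha\) algebraic. Comparison with \eqref{eq:asymptotic} gives \(\alpha=\gamma^k\pi^{-k\nu/2}\), which contradicts the transcendence of \(\pi\).
\end{proof}

\subparagraph*{Varieties and Lattices.}
We use two classical inequalities.
\begin{itemize}
\item \emph{B\'ezout's inequality.} A subset of \(\CC^r\) defined by polynomials of degree at most \(D\), where \(D\ge1\), has at most \(D^{r-f}\) irreducible components of dimension \(f\) (cf.\ \cite[Section 12.3]{F98}).
\item \emph{Blichfeldt's inequality} \cite{B21}. Suppose that the points of a lattice of covolume \(\kappa\) lying in a convex body \(\mathcal K\subset\mathbb R^f\) affinely span \(\mathbb R^f\). Then there are at most \(f!\operatorname{vol}(\mathcal K)/\kappa+f\) of them.
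\end{itemize}

\subparagraph*{Transcendental Number Theory.}
The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. Let \(Q\in\Z[y]\) have degree at most \(K\) and length at most \(\ell\), and let \(\alpha\) be algebraic of degree at most \(\delta\). \emph{Liouville's inequality} \cite[Chapter 3]{W00} states that
\begin{equation}\label{eq:liouville}
Q(\alpha)=0\qquad\text{or}\qquad\log|Q(\alpha)|\ge-\delta\bigl(\log\ell+K\hgt(\alpha)\bigr).
\end{equation}

For \(x\in\frac1q\Z\setminus\Z\), define a function on \((\Z/q\Z)^\times\) by \(\beta_x(t):=\{tx\}-\frac12\). Call a pair \((a,b)\in I_q^2\) \emph{admissible} if \(a+b\ne1\). Its \emph{type} is the function \(\beta_a+\beta_b+\beta_{-a-b}\), which takes only the values \(\pm\frac12\). Put \(\mathrm B(a,b):=\Gamma(a)\Gamma(b)/\Gamma(a+b)\).

Wolfart and W\"ustholz showed that every linear relation among beta values comes from an equality of types, that is, from the Deligne--Koblitz--Ogus relations.

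\begin{theorem}[\cite{WW85}; see also \cite{W06}]\label{thm:WW}
If the admissible pairs \((a_1,b_1),\ldots,(a_m,b_m)\) have distinct types, then \(\mathrm B(a_1,b_1),\ldots,\mathrm B(a_m,b_m)\) are linearly independent over \(\Qbar\).
\end{theorem}

\section{Gamma Products with Two Factors}\label{sec:two}

We begin with pairs, for which Theorem~\ref{thm:WW} supplies the transcendence input. To count with it, we must know that a type is shared by few pairs.

\begin{proposition}\label{prop:types}
There is an absolute constant \(C\) such that, for every \(q\), at most \(C\) admissible pairs have any given type.
\end{proposition}

\begin{proof}
Give the functions on \((\Z/q\Z)^\times\) the inner product \(\langle\cdot,\cdot\rangle\) and norm \(\|\cdot\|_2\) of the uniform probability measure. In this proof, ``bounded'' means bounded independently of \(q\).

If \(x\in\frac1q\Z\) has order \(r\) modulo \(1\), then the mean of \(\eu^{2\pi\iu tx}\) is the normalised Ramanujan sum \(\mu(r)/\varphi(r)\). By Weyl's criterion, the distribution of \(\{tx\}\), which depends only on \(r\), tends to the uniform distribution as \(r\to\infty\). In particular \(\|\beta_x\|_2\to1/\sqrt{12}\). Also \(\|\beta_x\|_2<1/2\) for each \(r\ge2\). So there is an absolute \(\eta>0\) with \(\|\beta_x\|_2\le1/2-\eta\) for all \(x\).

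Fix \(\varepsilon\in(0,1]\). We claim that, for each \(x\), only boundedly many \(y\) modulo \(1\) satisfy \(|\langle\beta_x,\beta_y\rangle|\ge\varepsilon\).

There is a finite set \(\mathcal F\) of \(1\)-periodic sine polynomials, depending only on \(\varepsilon\), such that every \(\beta_x\) is within \(\varepsilon/4\) in norm of \(t\mapsto f(tx)\) for some \(f\in\mathcal F\). Indeed, by equidistribution one partial Fourier sum of \(\{\cdot\}-1/2\) serves for all large orders, and for each remaining order we interpolate exactly. If \(|\langle\beta_x,\beta_y\rangle|\ge\varepsilon\), then the two approximants have inner product at least \(\varepsilon/2\) in modulus. Expanding them, we find bounded non-zero integers \(j,k\) for which the mean of \(\eu^{2\pi\iu t(jx+ky)}\) is bounded away from zero. Then \(jx+ky\) has bounded order modulo \(1\), and the claim follows.

Now suppose that \(\beta_a+\beta_b+\beta_c=\beta_{a'}+\beta_{b'}+\beta_{c'}\), where \(c=-a-b\) and \(c'=-a'-b'\). The inner product of the two sides is \(1/4\), so one of its nine terms is at least \(1/36\). By the claim, one of \(a',b',c'\) lies in a set of bounded size determined by \((a,b)\). By symmetry, say it is \(a'\). Then
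\[
\beta_a+\beta_b+\beta_c-\beta_{a'}=\beta_{b'}+\beta_{c'},
\]
and this function has norm at least \(\eta\). So one of the eight terms in the inner product of the two sides has modulus at least \(\eta^2/8\). This leaves boundedly many choices for one of \(b',c'\), and the other is then determined.
\end{proof}

\begin{theorem}\label{thm:sqrt}
We have \(|\cA(q)|\le\sqrt{Cq}\). Consequently, \(\Gamma(a)\) is transcendental for all but \(O(Q^{3/2})\) of the \((3/\pi^2+o(1))Q^2\) rationals \(a\in(0,1)\) with denominator at most \(Q\).
\end{theorem}

\begin{proof}
By reflection, every pair in \(\cA(q)^2\) is admissible. At least \(|\cA(q)|^2/q\) of these pairs have the same sum \(c\) modulo \(1\). Their beta values are all algebraic multiples of \(1/\Gamma(c)\), so by Theorem~\ref{thm:WW} they have the same type. Proposition~\ref{prop:types} gives \(|\cA(q)|^2/q\le C\). The second assertion follows on summing over \(q\le Q\).
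\end{proof}

\begin{example}
The pairs \((3/11,5/11)\) and \((4/11,4/11)\) have the same sum. At \(t=3\) their types take the values \(1/2\) and \(-1/2\). Hence the hypergeometric limit
\[
\prod_{k=0}^\infty\frac{(11k+4)^2}{(11k+3)(11k+5)}=\frac{\Gamma(3/11)\Gamma(5/11)}{\Gamma(4/11)^2}
\]
is transcendental, and so is at least one of the three gamma values in it.
\end{example}

A second use of reflection puts all the beta values on a common footing, whatever the sum of their arguments.

\begin{theorem}\label{thm:dim}
The \(\Qbar\)-span of \(\{\Gamma(a):a\in I_q\}\) has dimension at least \(((q-1)(q-2)/C)^{1/3}\).
\end{theorem}

\begin{proof}
Let \(D\) be the dimension. The products of three gamma values with denominator \(q\) span a space of dimension at most \(D^3\). For each admissible pair,
\[
\pi\,\mathrm B(a,b)=\sin(\pi(a+b))\,\Gamma(a)\Gamma(b)\Gamma(1-a-b)
\]
lies in this space. There are \((q-1)(q-2)\) admissible pairs, and so at least \((q-1)(q-2)/C\) types. Now apply Theorem~\ref{thm:WW}.
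\end{proof}

\begin{remark}
Pairs cannot take us below the square root. There are subsets of \(\Z/q\Z\) of size comparable to \(\sqrt q\) in which distinct unordered pairs have distinct sums.
\end{remark}

\section{Gamma Products with Many Factors}\label{sec:many}

A subset of \(I_q\) that is much larger than \(q^{1/h}\) contains many \(h\)-tuples with the same sum. Our main theorem turns this into a bound for values of bounded degree.

\begin{theorem}\label{thm:main}
For all integers \(q\ge3\), \(d\ge1\) and \(h\ge2\),
\[
|\cA_d(q)|\le q^{1/h}\,(3000\,h^3d^h\log q)^{2h}.
\]
\end{theorem}

We record two consequences in Section~\ref{ssec:cor} and give the proof in Section~\ref{ssec:proof}.

\subsection{Values of Small Degree}\label{ssec:cor}

\begin{corollary}\label{cor:rational}
As \(q\to\infty\), all but \(\exp(O(\sqrt{\log q\log\log q}))\) of the gamma values with denominator \(q\) are irrational.
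\end{corollary}

\begin{proof}
Take \(d=1\) and \(h=\lceil\sqrt{\log q/\log\log q}\,\rceil\).
\end{proof}

\begin{corollary}\label{cor:degree}
For every \(\varepsilon\in(0,1)\) there is an \(\eta>0\) such that, for all large \(q\), at most \(q^\varepsilon\) of the gamma values with denominator \(q\) are algebraic of degree at most \(q^\eta\).
\end{corollary}

\begin{proof}
Take \(h=\lceil3/\varepsilon\rceil\) and \(\eta=\varepsilon/(6h^2)\). The bound in Theorem~\ref{thm:main} is then at most \(q^{2\varepsilon/3}(3000h^3\log q)^{2h}\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

Fix \(q\), \(d\) and \(h\). We may assume that \(A:=\cA_d(q)\) is non-empty. Put
\[
X:=(A+\Z)^h\qquad\text{and}\qquad\delta:=d^h.
\]
For \(x\in X\), each \(\Gamma(x_i)\) is algebraic of degree at most \(d\). So \(G(x)\) is a non-zero algebraic number of degree at most \(\delta\). We shall use the constants
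\[
\lambda:=30h^2\log q,\qquad K:=\lceil(15\delta\lambda)^h\rceil,\qquad\Delta:=2hK^2,\qquad\Theta:=h^2(2h)^h\Delta.
\]

A \emph{flat} is an affine subspace \(L\subset\CC^h\) that is defined over \(\Q\), meets \(X\), and on which \(s_1+\cdots+s_h\) is constant. Its dimension \(r\) is at most \(h-1\). The integer vectors parallel to \(L\) form a lattice \(\Lambda_L\) of rank \(r\), and \(X\cap L\) is a finite union of cosets of \(\Lambda_L\). Hence, with
\[
X_L(R):=\{x\in X\cap L:\|x\|\le R\},
\]
the limit \(\dens(L):=\lim_{R\to\infty}|X_L(R)|/R^r\) exists. Our aim is to show that \(\dens(L)\le\Theta^r\).

Below, \(R\) is an integer tending to infinity. Implied constants, and the meaning of ``large'', may depend on \(q,d,h,L\) and the numbers \(\Gamma(a)\) for \(a\in A\). This is why the heights of those numbers do not enter the final bound.

\subparagraph*{An Auxiliary Function.}

\begin{lemma}\label{lem:aux}
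Let \(L\) be a flat of dimension \(r\ge1\). For all large \(R\) there are polynomial functions \(p_0,\ldots,p_{K-1}\) on \(L\), not all zero and of degree at most \(rKR\), such that
\[
\sum_{k=0}^{K-1}p_k(x)G(x)^k=0\qquad\text{for every }x\in X_L(R).
\]
\end{lemma}

\begin{proof}
Choose \(r\) of the coordinates \(s_i\) on which a basis of \(\Lambda_L\) has a minor of largest modulus, and call them \(w_1,\ldots,w_r\). They parametrise \(L\) by a rational affine map \(s=s(w)\). By Cramer's rule, its linear coefficients have modulus at most \(1\). So \(\|w\|\le3R\) implies \(\|s(w)\|\le3hR\) for large \(R\). As the sum of the \(s_i\) is constant, Lemma~\ref{lem:growth} then gives \(|G(s(w))|\le\eu^{19h^2R}\).

Put \(D:=KR\), and consider the \(N:=KD^r\) entire functions
\[
\phi_{j,k}(w):=\binom{qw_1}{j_1}\cdots\binom{qw_r}{j_r}\,G(s(w))^k\qquad(0\le j_i<D,\ 0\le k<K).
\]
They are real for real \(w\). If \(\|w\|\le3R\), then \(|qw_i|\le qD\), and so
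\[
\left|\binom{qw_i}{j_i}\right|\le\frac{((q+1)D)^{j_i}}{j_i!}\le(q+1)^D\eu^D\le q^{3D}.
\]
Thus both \(\phi_{j,k}\) and its product of binomials have modulus at most \(\eu^{\lambda D}\) on \(\|w\|\le3R\).

Let \(\Phi=\sum p_{j,k}\phi_{j,k}\), where the \(p_{j,k}\) are integers of modulus at most \(\eu^{\lambda D}\). Expand \(\Phi(w)=\sum_\nu c_\nu(w/R)^\nu\) over multi-indices \(\nu\). For large \(R\) we have \(N\le\eu^{\lambda D}\), so Cauchy's inequalities give
\begin{equation}\label{eq:cauchy}
|c_\nu|\le3^{-|\nu|}\eu^{3\lambda D}.
\end{equation}

Put \(U:=5\delta\lambda D\) and \(T:=\lceil2U\rceil\le11\delta\lambda D\). At least \(\eu^{\lambda DN}\) integer vectors \((p_{j,k})\) have all their entries in \([0,\eu^{\lambda D}]\). Each gives a real vector \((c_\nu)_{|\nu|<T}\) with at most \(T^r\) entries. By \eqref{eq:cauchy}, these real vectors are covered by at most
\[
(2\eu^{3\lambda D+2U}+1)^{T^r}\le\eu^{3UT^r}
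\]
cubes of side \(\eu^{-2U}\). Since \(r\le h-1\), the choice of \(K\) ensures that
\[
3UT^r\le\lambda D\cdot15\delta(11\delta\lambda)^rD^r<\lambda DN.
\]
So two of the integer vectors fall in the same cube. We take their difference as the coefficient vector of \(\Phi\). It is non-zero, \eqref{eq:cauchy} still holds, and \(|c_\nu|\le\eu^{-2U}\) for \(|\nu|<T\). Moreover \(\sum_{|\nu|\ge T}3^{-|\nu|}=O(\eu^{-T})\). Therefore, for large \(R\) and \(\|w\|\le R\),
\begin{equation}\label{eq:small}
|\Phi(w)|\le T^r\eu^{-2U}+O(\eu^{3\lambda D-2U})<\eu^{-U}.
\end{equation}

Now let \(x=s(w)\in X_L(R)\). Each \(qw_i\) is an integer, so \(\Phi(w)=Q(G(x))\) for some \(Q\in\Z[y]\) of degree less than \(K\) and length at most \(\eu^{3\lambda D}\). Lemma~\ref{lem:height} gives \(\hgt(G(x))\le\lambda R\) for large \(R\). If \(\Phi(w)\ne0\), then \eqref{eq:liouville} yields \(|\Phi(w)|\ge\eu^{-4\delta\lambda D}>\eu^{-U}\), contrary to \eqref{eq:small}. So \(\Phi(w)=0\).

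Finally, put \(p_k:=\sum_jp_{j,k}\prod_i\binom{qw_i}{j_i}\). The products of binomials are linearly independent, so some \(p_k\) is non-zero.
\end{proof}

\subparagraph*{Eliminating the Gamma Product.}
This is the step that uses reflection and the transcendence of \(\pi\).

\begin{lemma}\label{lem:eliminate}
Let \(L\) be a flat of dimension \(r\ge1\). For all large \(R\), some non-zero polynomial function on \(L\) of degree at most \(\Delta R\) vanishes on \(X_L(R)\).
\end{lemma}

\begin{proof}
Fix a non-zero \(u\in\Lambda_L\); its entries sum to zero. Apply Lemma~\ref{lem:aux} with \(2R\) in place of \(R\), and let \(S:=\{k:p_k\ne0\}\). For an integer \(t\ge0\), the quotient \(\rho_t(s):=G(s+tu)/G(s)\) is a product of factors \((s_i+\ell)^{\pm1}\) with \(\ell\in\Z\). No such factor has a zero or a pole on \(X\). Consider the following rational function on \(L\):
\[
E(s):=\det\bigl(p_k(s+tu)\,\rho_t(s)^k\bigr)_{0\le t<|S|,\ k\in S}.
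\]

Let \(x\in X_L(R)\). For large \(R\) we have \(x+tu\in X_L(2R)\) whenever \(0\le t<K\). So the non-zero vector \((G(x)^k)_{k\in S}\) lies in the kernel of the matrix at \(x\), and \(E(x)=0\).

We next show that \(E\) is not identically zero. The set \(X\cap L\) contains a coset of \(\Lambda_L\), so it is Zariski dense in \(L\). Choose \(x\in X\cap L\) with \(p_k(x)\ne0\) for all \(k\in S\). Each \(p_k(x+nu)\) is then a non-zero polynomial in \(n\). By Lemma~\ref{lem:reflection}, the sequences
\[
v_k(n):=p_k(x+nu)\,G(x+nu)^k\qquad(k\in S)
\]
are hypergeometric and pairwise dissimilar. We have
\[
\det(v_k(n+t))=E(x+nu)\prod_{k\in S}G(x+nu)^k,
\]
so Lemma~\ref{lem:casorati} shows that \(E\ne0\).

The denominators in \(E\) are cleared by a product of factors \(s_i+\ell\) that does not depend on \(R\). The resulting polynomial has degree at most \(2rK^2R+O(1)\), which is at most \(\Delta R\) for large \(R\).
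\end{proof}

\subparagraph*{Counting Points on Flats.}
The hypersurface from Lemma~\ref{lem:eliminate} passes through a periodic set, so many of its translates pass through the same points. We use these translates to cover the set by smaller flats.

\begin{lemma}\label{lem:density}
Every flat \(L\) of dimension \(r\) satisfies \(\dens(L)\le\Theta^r\).
\end{lemma}

\begin{proof}
We use induction on \(r\). A flat of dimension \(0\) has density \(1\), so let \(r\ge1\). Write \(\Lambda=\Lambda_L\), and fix a set \(Y\) of representatives for the cosets of \(\Lambda\) in \(X\cap L\). Let \(n\) be a large integer, and put \(\Lambda(j):=\{k\in\Lambda:\|k\|\le jn\}\).

Lemma~\ref{lem:eliminate} gives a non-zero polynomial \(p\) on \(L\), of degree at most \(h\Delta n\), that vanishes on \(X_L(hn)\). For \(0\le j\le r\), let
\[
Z_j:=\{s\in L:p(s+k)=0\text{ for all }k\in\Lambda(j)\}.
\]
Then \(L\ne Z_0\supseteq\cdots\supseteq Z_r\), and \(Z_{j+1}+\Lambda(1)\subseteq Z_j\). Also \(Y\subseteq Z_r\), because \(Y+\Lambda(r)\subseteq X_L(hn)\) for large \(n\). By B\'ezout's inequality,
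\begin{equation}\label{eq:bezout}
Z_j\text{ has at most }(h\Delta n)^{r-f}\text{ components of dimension }f.
\end{equation}

\emph{Step 1: a component with many translates.}
Fix \(x\in Y\). Let \(f_j\) be the largest dimension of a component of \(Z_j\) that meets \(x+\Lambda(r-j)\). Then \(r-1\ge f_0\ge\cdots\ge f_r\ge0\), so \(f_j=f_{j+1}=:f\) for some \(j<r\). Choose an \(f\)-dimensional component \(V\) of \(Z_{j+1}\) through a point \(x'\in x+\Lambda(r-j-1)\).

For \(k\in\Lambda(1)\), the irreducible variety \(V+k\) lies in \(Z_j\) and contains the point \(x'+k\) of \(x+\Lambda(r-j)\). Its dimension is \(f_j\). By the definition of \(f_j\), it is therefore a component of \(Z_j\).

\emph{Step 2: \(V\) is a flat, and its direction lies in a finite set independent of \(n\).}
This is clear if \(f=0\), so let \(f\ge1\). Let \(\Lambda':=\{k\in\Lambda:V+k=V\}\), and let \(W\) be the complex span of \(\Lambda'\). As \(V\) is Zariski closed, \(V+W=V\). In particular \(\dim W\le f\).

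Each translate of \(V\) arises from at most \(|\Lambda'\cap\Lambda(2)|\) vectors \(k\in\Lambda(1)\). So Step~1 and \eqref{eq:bezout} give
\begin{equation}\label{eq:stabiliser}
|\Lambda'\cap\Lambda(2)|\ge\frac{|\Lambda(1)|}{(h\Delta n)^{r-f}}\ge\varepsilon n^f,
\end{equation}
where \(\varepsilon>0\) is independent of \(n\). A linear space of dimension less than \(f\) contains at most \((4n+1)^{f-1}\) points of \(\Lambda(2)\). For large \(n\), it follows that \(\Lambda'\cap\Lambda(2)\) spans \(W\) and that \(\dim W=f\). Hence \(V=x'+W\) is a flat.

By \eqref{eq:stabiliser} and Blichfeldt's inequality, the covolume of \(\Lambda'\) in its real span is bounded independently of \(n\). This covolume is the Euclidean length of the integer vector of \(f\times f\) minors of a basis of \(\Lambda'\), and that vector determines \(W\). So there are finitely many possibilities for \(W\).

\emph{Step 3: the count.}
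Up to translation by \(\Z^h\), only finitely many flats have a direction from the finite set in Step~2. Let \(V'\) be any flat with such a direction, of dimension \(f<r\). If \(X_{V'}(hn)\) is non-empty, translate one of its points into \((0,1)^h\) by an integer vector. The whole set then moves into \(\|s\|\le2hn+1\). The induction hypothesis gives, uniformly in \(V'\),
\begin{equation}\label{eq:subflat}
|X_{V'}(hn)|\le(\Theta^f+o(1))(2hn)^f.
\end{equation}

As \(x\) ranges over \(Y\), the sets \(x'+\Lambda(1)\) are disjoint subsets of \(X_L(hn)\). Together they have \(|Y|\,|\Lambda(1)|=(\dens(L)+o(1))n^r\) points. By Steps~1 and~2, each of these points lies on a component of some \(Z_j\), with \(j<r\), to which \eqref{eq:subflat} applies. We combine this with \eqref{eq:bezout}, divide by \(n^r\), and let \(n\to\infty\). Since \(\Delta\le\Theta\), we obtain
\[
\dens(L)\le r\sum_{f=0}^{r-1}(h\Delta)^{r-f}(2h\Theta)^f\le h^2(2h)^h\Delta\,\Theta^{r-1}=\Theta^r.\qedhere
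\]
\end{proof}

\subparagraph*{Tuples with Equal Sums.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sum of a tuple in \(A^h\) takes fewer than \(hq\) values. So some value \(c\) is attained by at least \(|A|^h/(hq)\) tuples. These tuples lie on the flat \(L=\{s:s_1+\cdots+s_h=c\}\), in distinct cosets of \(\Lambda_L\).

Any integers \(k_1,\ldots,k_{h-1}\) of modulus at most \(R/h\) extend to a vector in \(\Lambda_L\) of norm at most \(R\). So each coset contributes at least \(h^{-(h-1)}\) to \(\dens(L)\). By Lemma~\ref{lem:density},
\[
\frac{|A|^h}{h^hq}\le\dens(L)\le\Theta^{h-1},
\]
and therefore \(|A|\le q^{1/h}h\Theta\). Finally, \(K\le2(450h^2d^h\log q)^h\) and \(8h^4\le16^h\), so
\[
h\Theta=2h^4(2h)^hK^2\le(32h)^h(450h^2d^h\log q)^{2h}\le(3000h^3d^h\log q)^{2h}.\qedhere
\]
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subparagraph*{Summary.}
The gamma function takes transcendental values at almost all rational points, and it takes rational values at no more than \(q^{o(1)}\) points of \(I_q\). Both results come from gamma products whose arguments have a fixed sum. Apart from Liouville's inequality, the only transcendence result quoted in the proof of the second is the transcendence of \(\pi\).

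\subparagraph*{Obstacles.}
Our arguments need many exact coincidences among sums of exceptional arguments. A single value such as \(\Gamma(1/5)\) provides none. Further, the degree \(d\) enters Theorem~\ref{thm:main} through Liouville's inequality, and we do not know how to remove it. For algebraic values of unrestricted degree, our best bound is \(O(\sqrt q)\).

\subparagraph*{Directions for Future Work.}
It is natural to ask whether \(|\cA(q)|\le q^{o(1)}\), and whether \(|\cA_1(q)|\) is bounded by a power of \(\log q\). Sparse families of arguments are another test. For example, our results do not show that \(\Gamma(1/n)\) is irrational for almost all integers \(n\).

\appendix
\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
After rescaling the variable by \(R\), Hankel's formula reads
\[
\frac1{\Gamma(z)}=\frac{R^{1-z}}{2\pi\iu}\int\eu^{Rw}w^{-z}\,dw.
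\]
The contour consists of the unit circle and the two sides of \((-\infty,-1]\). On the circle, the integrand has modulus at most \(\eu^{(1+\pi)R}\). At \(w=-x\) with \(x\ge1\), it has modulus at most \(\eu^{\pi R}x^R\eu^{-Rx}\le\eu^{\pi R}\eu^{-Rx/2}\). Hence
\[
|1/\Gamma(z)|\le R^{-\operatorname{Re}z}\cdot2R\,\eu^{(1+\pi)R}\le R^{-\operatorname{Re}z}\,\eu^{6R}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:height}]
For \(b\in I_q\) and an integer \(k\ge0\), put
\[
\theta(b,k):=\frac{b(b+1)\cdots(b+k-1)}{k!}=(-1)^k\binom{-b}{k}\in(0,1].
\]
This number is \(p\)-integral for each prime \(p\nmid q\). Since no prime divides \(k!\) more than \(k\) times, \(q^{2k}\theta(b,k)\) is an integer. Thus \(\hgt(\theta(b,k))\le2k\log q\). We also have
\[
\frac{\Gamma(b+k)}{\Gamma(b)}=k!\,\theta(b,k)\qquad\text{and}\qquad\frac{\Gamma(b-k)}{\Gamma(b)}=\frac{(-1)^k}{k!\,\theta(1-b,k)}.
\]

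Write \(x_i=a_i+k_i\), so that \(|k_i|\le R\). The factors \(\theta\) contribute at most \(2hR\log q\) to the height of \(G(x)/G(a)\). Let \(N_+\) and \(N_-\) be the sums of \(|k_i|\) over the positive and the negative \(k_i\) respectively. The factorials combine into \(N_-!/N_+!\) times a quotient of two multinomial coefficients, which are at most \(h^{N_+}\) and \(h^{N_-}\). This quotient has height at most \(hR\log h\). Lastly, \(|N_+-N_-|\le|c|+h\), so \(N_-!/N_+!\) has height \(O(\log R)\).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:casorati}]
Dividing the \(k\)th column by \(v_k(n)\) gives a matrix over \(\CC(n)\). If the determinant vanishes for all large \(n\), then the rows of this matrix are dependent. So some non-zero operator \(\mathcal L=\sum_{t<m}c_t(n)\sigma^t\) annihilates every \(v_k\), where \(\sigma\) is the shift and \(c_t\in\CC(n)\).

We show by induction on \(m\) that no such operator exists. This is clear for \(m=1\). For \(m>1\), put \(r_k:=\sigma v_k/v_k\), and divide on the right to get \(\mathcal L=\mathcal L'(\sigma-r_1)+g\) with \(g\in\CC(n)\). Applying both sides to \(v_1\) gives \(g=0\). So \(\mathcal L'\) is non-zero, has order less than \(m-1\), and annihilates \((r_k-r_1)v_k\) for \(2\le k\le m\). Here \(r_k\ne r_1\), since \(v_k/v_1\) is not constant. These \(m-1\) sequences are hypergeometric and pairwise dissimilar, which contradicts the induction hypothesis.
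\end{proof}

\end{document}
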